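# The Ragsdale conjecture fails for pseudoholomorphic M-curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The surviving case of Ragsdale's 1906 conjecture says that a maximal real plane curve of degree $2k$ has at most $\frac32k(k-1)+1$ even ovals and at most as many odd ovals. We disprove both bounds for real pseudoholomorphic curves, and hence for Viro's flexible curves. Our first counterexample has degree 32. In large degree we obtain $\frac{47}{30}k^2-O(k)$ even ovals.

## 1. Introduction

A nonsingular real plane curve of degree $2k$ has at most
$$M=(2k-1)(k-1)+1$$
ovals. It is an *M-curve* if it has exactly $M$. An oval is *even* or *odd* according to the parity of the number of ovals surrounding it. Let $p$ and $n$ be the numbers of even and odd ovals, and put $R=\frac32k(k-1)+1$.

Ragsdale [Ra] conjectured that $p\le R$ and $n\le R-1$. After Viro [V1] found M-curves with $n=R$, the conjecture took the form
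$$p\le R,\qquad n\le R. \tag{1}$$
For M-curves, (1) is equivalent to $|p-n|\le k^2$.

**Previous results.**

- Itenberg [I1] disproved (1) for non-maximal curves, with $p=\frac{13}8k^2+O(k)$. Haas, Itenberg and, for pseudoholomorphic curves, Santos improved the constant. Brugallé [Br] reached the optimal asymptotic value $\frac74k^2$. None of these examples is an M-curve.
- For M-curves the conjecture has remained open [BBR]. Haas [Ha] proved that M-curves obtained by unimodular combinatorial patchworking satisfy $p\le R$ and $n\le R+3$. Recent work on such curves in degrees 8 and 9 is in [G1, G2]. The preprint [NP], whose full text I have not seen, concerns non-primitive patchworking.
- A topological proof of (1) for M-curves has been suggested, for example in [Ga, §3.1].

To my knowledge, no M-curve violating (1) was known in the algebraic, pseudoholomorphic or flexible category.

A *nonsingular real pseudoholomorphic curve* of degree $d$ is a smooth, closed, conjugation-invariant symplectic surface in $\mathbb{CP}^2$ of homological degree $d$. Such a surface is $J$-holomorphic for a tame almost complex structure $J$ that makes conjugation antiholomorphic [O2, §1].

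For $j\ge0$, let $m_j$ be the largest integer satisfying
$$m_j\equiv k-1\pmod 2,\qquad 5m_j\le k-11-6j .$$
Put
$$E(k)=\sum_{j:\ m_j\ge1}(4m_j-1)=\frac{k^2}{15}+O(k).$$

**Theorem.** *Let $k\ge16$. There is a nonsingular real pseudoholomorphic M-curve of degree $2k$ with*
$$p\ \ge\ \tfrac32k(k-1)+E(k).$$
*If $k$ is odd, there is also one with $n\ge\frac32k(k-1)+E(k)$.*

Thus $p\le R$ fails for every even $k\ge16$, and both inequalities in (1) fail for every odd $k\ge21$. In degree 32 we get $p\ge363>361$. In degree 42 we get $n\ge637>631$.

Pseudoholomorphic curves are flexible curves in Viro's sense [V2]. So no argument valid for flexible or pseudoholomorphic curves can prove (1) for M-curves, even with an error $o(k^2)$.

**The algebraic case is not decided here.** The theorem does leave only two possibilities. Either (1) fails for an algebraic M-curve of degree 32, or some arrangement of ovals is realizable pseudoholomorphically but not algebraically in the same degree. The existence of such an arrangement is stated as an open problem in [O2, §2].

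**Method and credits.** The scheme resembles the tiling method of Coles, Dutta, Jiang, Morrison and Scharf [C+, §§3, 5]. One lays a row of tiles in a lattice polygon, proves regularity by gluing height functions and pulling, and reads a global invariant off the tiles. Here the tiles carry real curves instead of graphs.

Our tile is modelled on Brugallé's trigonal curve and its mirror image [Br]. We surround it with Harnack sign distributions [I2], changed along edges as in Haas's theory of splits [Ha]. Two further ingredients make the curve maximal.

First, we tile the triangle of $\mathbb P(1,1,4)$, a well-known degeneration of the plane. Two of its sides contain the same parity classes of lattice points, which is false for the standard triangle.

Second, each tile stores many non-real branch points in an annulus. At the end we move them to the real axis, in the spirit of Orevkov's braid method [O1]. This is the only non-algebraic step.

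## 2. Viro's theorem

Let $F$ be a real Laurent polynomial with Newton polygon $\Gamma$. It is *nondegenerate* if $F$ and its truncations to the edges of $\Gamma$ define nonsingular curves in $(\mathbb C^*)^2$.

The moment map identifies each open quadrant of $(\mathbb R^*)^2$ with the interior of a copy of $\Gamma$. The *chart* of $F$ is the closure of $\{F=0\}$ in these four copies, together with the sign of $F$ on the complement. Its endpoints on an edge correspond to the real roots of the truncation, ordered by absolute value. We label the quadrants $++,\ +-,\ -+,\ --$.

**Viro's theorem** ([V3]; [IMS, Ch. 2]). *Let a lattice polygon $\Delta$ have a regular subdivision: its cells are lattice polygons and are the domains of linearity of a convex function $\nu$. Choose real numbers $\gamma_{ij}$ so that, for each cell $\Gamma$, the polynomial $F_\Gamma=\sum_{(i,j)\in\Gamma}\gamma_{ij}x^iy^j$ is nondegenerate with Newton polygon $\Gamma$. Then for small $t>0$ the polynomial*
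$$F_t=\sum\gamma_{ij}\,t^{\nu(i,j)}x^iy^j$$
*is nondegenerate. Up to face-preserving homeomorphisms of the four copies of $\Delta$, its chart is obtained by gluing the charts of the $F_\Gamma$.*

For a unimodular triangle, the chart in the quadrant $(\theta_1,\theta_2)$ is found as follows. Give each vertex $(i,j)$ the sign of $\gamma_{ij}\theta_1^i\theta_2^j$, and separate unequal signs by a segment.

Call an oval *marked* if it bounds a disk in an open quadrant and the polynomial is positive throughout the interior of that disk.

## 3. The tile

Let $N\ge2$ be even. Name the lattice points
$$a=(0,1),\quad e=(N,1),\quad u=(2N+1,2),\quad b=(N+1,3),$$
$$v=(1,4),\quad c=(0,2),\quad f=(-1,1),\quad w=(0,5).$$
Let $G$ be the convex pentagon $aeuvc$. It has $3N$ interior lattice points, and $b$ is the midpoint of $uv$. For $N=4$ the points are arranged as follows, with stars at the interior points of $G$.

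```
   w
   .  v
   .  *  *  *  *  b
   c  *  *  *  *  *  *  *  *  u
f  a  .  .  .  e
```

Put $q(X)=C\prod_{i=1}^N(X-i)$ and $P(X)=Xq(X)^2$. Choose constants in this order:

1. $C>0$ such that $P(i-\frac12)>5$ for $i=1,\dots,N$;
2. $\rho>N$ such that $|P|\ge100$ for $|X|\ge\rho$;
3. $\lambda\in(0.99,1)$ such that $(1-\lambda)|P|<1$ for $|X|\le\rho$;
4. $\rho'>\rho$ such that $(1-\lambda)|P|>1$ for $|X|\ge\rho'$.

For small $\delta>0$, define
$$g_0=Y(Y-q)\bigl(XY(Y-\lambda q)+1\bigr),\qquad g=g_0+\delta XY^2 .$$
Expanding gives
$$g_0=XY^4-(1+\lambda)XqY^3+(\lambda Xq^2+1)Y^2-qY .$$
So $g$ has Newton polygon $G$. Its coefficients are positive at $u,v,c$ and negative at $a,e,b$.

The truncations to the two non-primitive edges $ae$ and $uv$ are
$$-qY\qquad\text{and}\qquad XY^2(Y-CX^N)(Y-\lambda CX^N).$$
Both have simple roots. Also $g_0/(XY^2)$ has finitely many critical values. Hence $g$ is nondegenerate for small $\delta>0$.

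On the edge $uv$, the end $Y\sim q$ is nearer to $v$ than the end $Y\sim\lambda q$. We place these ends on $vb$ and $bu$ respectively. On $ae$, "root $i$" means the point $X=i$.

**Lemma 1.** *The chart of $g$ consists of $N$ marked ovals and the following arcs.*

| arc | quadrant | endpoints |
|---|---|---|
| $A_1$ | $++$ | $ac$ and root $1$ |
| $A_{2,i}$, $1\le i<N$ | $(+,(-1)^i)$ | roots $i$ and $i+1$ |
| $A_3$ | $++$ | root $N$ and $vb$ |
| $A_4$ | $++$ | $bu$ and $ue$ |
| $A_5$ | $-+$ | $ac$ and $cv$ |
| $A_6$ | $-+$ | $vb$ and $bu$ |
| $A_7$ | $--$ | $cv$ and $ue$ |

*The arcs $A_4,A_5,A_6$ cut off disks containing $u,c,b$ respectively, and $g>0$ inside these disks.*

*Proof.* In the torus, $\{g_0=0\}$ is the union of the graph $B=\{Y=q\}$ and the curve $B'=\{XY(Y-\lambda q)+1=0\}$. They meet where $(1-\lambda)P=-1$. The discriminant of $B'$ with respect to $Y$ is $X(\lambda^2P-4)$.

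*The half-plane $X>0$.* Here $B$ and $B'$ are disjoint, and $B$ gives $A_1$, the $A_{2,i}$ and $A_3$.

The polynomial $\lambda^2P-4$ has two roots in each interval $(i-1,i)$, $1\le i\le N$, and one in $(N,\infty)$. Its degree is $2N+1$, so these are all its roots. Thus $B'$ consists of $N$ ovals and one unbounded arc, all in the region $0<Y/q<\lambda$.

Between the two branches of $B'$, both $Y(Y-q)$ and the last factor of $g_0$ are negative. So $g_0>0$ there. The ends of the unbounded arc are $Y\sim\lambda q$ and $Y\sim1/(\lambda Xq)$. They lie on $bu$ and $ue$, so this arc is $A_4$.

*The half-plane $X<0$.* Here $q>0$, and $B$ runs from $ac$ to $vb$. The two roots $Y$ of $B'$ have product $1/X<0$. As $X\to0$ they behave like $\pm|X|^{-1/2}$, which corresponds to the edge $cv$. The negative branch ends on $ue$ and is $A_7$.

The positive branch ends on $bu$. Since $P'>0$ on $X<0$, it meets $B$ exactly once, transversally, over a point $X_0\in(-\rho',-\rho)$. We have $g_0>0$ between these two branches, that is, in the left and right sectors at the node. The term $\delta XY^2$ is negative at the node, so it separates these sectors. This produces $A_5$ and $A_6$.

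Elsewhere the real curve is nonsingular and transverse to the toric boundary. A small $\delta$ therefore changes it only by an isotopy. ∎

Now put $z=Y/q(X)$ and define
$$\mathbb A=\{\rho\le|X|\le\rho'\},\qquad K=\{X\in\mathbb A,\ |z-1|\le\tfrac12\}\subset(\mathbb C^*)^2 .$$
We say that a real holomorphic function $\varphi$, defined near $K$, *has property* $(*)$ if the following hold.

- Its zero divisor in $K$ is $(z-h(X))^2=D(X)$, where $h$ and $D$ are real holomorphic functions with $|h-1|<\frac18$ and $|D|<\frac1{16}$ on $\mathbb A$.
- $D$ has $4N+2$ zeros in $\mathbb A$, counted with multiplicity, and none on $\partial\mathbb A$.
- $D$ is positive on $[\rho,\rho']$ and at $-\rho$ and $-\rho'$.
- $D$ has exactly two zeros on $[-\rho',-\rho]$, both simple. At the real points of $K$ over the open interval between them, $\varphi<0$.

By Rouché's theorem, $(*)$ survives uniformly small real holomorphic perturbations of $\varphi$ near $K$.

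**Lemma 2.** *For small $\delta>0$, the polynomial $g$ has property $(*)$.*

*Proof.* Over $\mathbb A$ we have
$$g_0=q^2P\cdot z(z-1)\bigl(z(z-\lambda)+1/P\bigr),\qquad |1/P|\le\tfrac1{100}.$$
By Rouché's theorem, the last factor has exactly one root $z_1(X)$ in $|z-1|\le\frac12$, and $|z_1-1|<\frac1{10}$. So for $g_0$ we have $h=(1+z_1)/2$ and $D=(1-z_1)^2/4$.

The zeros of $1-z_1$ are those of $1-\lambda+1/P$, with the same multiplicities. There are $2N+1$ of them, all in the interior of $\mathbb A$. The only real one is the simple zero $X_0$.

Passing to $g$ preserves the inequalities and the number of zeros of $D$. On the real fibre of $K$ over $X_0$ we have $g_0\le0$, hence $g<0$. Thus the new $D$ is negative at $X_0$, and its double zero there splits into two simple real zeros. ∎

## 4. Tiling the triangle

Let $\Delta$ be the triangle with vertices $(0,0)$, $(4k,0)$, $(0,k)$. Call a lattice point *even* if both its coordinates are even.

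Counting by rows shows that $\Delta$ has $M-1$ interior lattice points. Of these, $\frac12(k-1)(k-2)$ are even and $\frac32k(k-1)$ are not.

The involution $\iota(x,y)=(4k-x-4y,\,y)$ preserves $\Delta$ and all parity classes. It exchanges the sides $x=0$ and $x+4y=4k$.

### Placing the tiles

Let $T$ be the number of indices $j\ge0$ with $m_j\ge1$. For each such $j$, put
$$r=5+6j,\qquad N=N_j=4m_j,\qquad \sigma^+=k-r-4-m_j,\qquad \sigma^-=\sigma^++8 .$$
By the definition of $m_j$, both $\sigma^\pm$ are even and at least $N+2$. Define affine unimodular maps
$$\Phi^\pm(X,Y)=\bigl(N-X+\sigma^\pm(Y-1),\ r\pm(Y-1)\bigr).$$
Both are the identity modulo 2, and they agree on the line $Y=1$. We write $G^\pm,u^\pm,\dots$ for images, and simply $a,e,f$ for the common images of those points.

Then $e=(0,r)$ lies on the side $x=0$. The points
$$w^\pm=\bigl(4(k-r\mp4),\ r\pm4\bigr)$$
lie on the side $x+4y=4k$. This is where we use that $4$ divides $N$.

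Put $o^\pm=(0,r\pm1)$, and let $Q_j$ be the quadrilateral $o^-w^-w^+o^+$. The segments from $f$ to $e$, $w^+$ and $w^-$ cut it into the triangle $W=fw^+w^-$ and two convex quadrilaterals $Q^\pm=feo^\pm w^\pm$.

In tile coordinates, $Q^\pm$ has vertices $(-1,1)$, $(N,1)$, $(N+\sigma^\pm,2)$, $(0,5)$. Since $\sigma^\pm\ge N+2$, it contains $u,b,v,c$ in its interior. In particular $G^\pm\subset Q^\pm$.

For odd $j$, we apply $\iota$ to this whole configuration and keep the same names.

The $Q_j$ are then pairwise disjoint. Indeed, the upper edge of $Q_j$ meets the two sides of $\Delta$ at heights $r+1$ and $r+4$. The lower edge of $Q_{j+1}$ meets the same sides at heights $r+2$ and $r+5$.

**Lemma 3.** *There is a regular subdivision of $\Delta$ with these properties.*

- *All the pentagons $G^\pm$ are cells.*
- *All the triangles $W$, $fac^\pm$, $fc^\pm v^\pm$, $fv^\pm w^\pm$ are unions of cells.*
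- *Every cell other than a $G^\pm$ is a unimodular triangle, except for one triangle on each edge $u^\pm v^\pm$. The only lattice point of that triangle besides its vertices is $b^\pm$.*

*Proof.* Suppose $\nu$ induces a subdivision, and $\mu$ is continuous on $\Delta$ and convex piecewise linear on each cell. For small $\varepsilon>0$, the function $\nu+\varepsilon\mu$ is convex and induces the refinement defined by $\mu$.

It suffices to specify $\mu$ on some cells, provided it is affine on the edges they share with the remaining cells. On the remaining cells we take the lower convex hull of the values at the vertices, with value 0 where none is prescribed.

We apply this in five steps.

1. Cut $\Delta$ along the upper and lower edges of the $Q_j$. These are disjoint chords, so a sum of absolute values of affine functions induces this subdivision.
2. Cut each $Q_j$ into $Q^+,Q^-,W$. The three angles at $f$ are less than $\pi$, so a maximum of three affine functions does this.
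3. On $Q^\pm$, take the lower hull with height 0 at $f,e,u,v$ and height 1 at $o,w$. The quadrilateral $feuv$ becomes a cell. So does $fvw$, because $w$ is the only one of these six points beyond the line $fv$.
4. On $feuv$, take height 1 at $f$ and height 0 at $a,e,u,v,c$. The cells are $G$, $fac$ and $fcv$. The functions for the two signs $\pm$ agree on $fe$.
5. Pull successively at each lattice point outside all the $G^\pm$. That is, take height $-1$ at that point and height 0 at the other vertices.

Step 5 does not alter any $G^\pm$. Afterwards, every cell containing a pulled point is a triangle with that point as a vertex. A cell containing no pulled point lies in some $Q^\pm$ and has all its vertices in $G^\pm$, so it equals $G^\pm$.

A non-vertex lattice point of a triangle must therefore lie inside an edge shared with some $G^\pm$. The edge $ae$ is shared by $G^+$ and $G^-$, so the point is $b^\pm$. ∎

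### Coefficients

For each $j$, let $S$ be the union of the six triangles $fac^\pm$, $fc^\pm v^\pm$, $fv^\pm w^\pm$. Let $Z$ be the closure of the part of $\Delta$ outside all the $G^\pm$, $S$ and $W$. It consists of $T+1$ pieces lying below, between and above the tiles. We call $Z$, the sets $S$ and the triangles $W$ *zones*.

On each $G^\pm$, use the coefficients of $g$. They agree on $ae$. At all other lattice points, use coefficients $\pm1$ with the signs below. The quadrants in brackets are explained in Section 5.

| zone | class $(0,0)$ | class $(0,1)$ | class $(1,0)$ | class $(1,1)$ |
|---|---|---|---|---|
| $Z$ | $-\ \ [+-]$ | $-\ \ [--]$ | $+\ \ [++]$ | $-\ \ [-+]$ |
| $S$ | $+\ \ [-+]$ | $-\ \ [++]$ | $+\ \ [--]$ | $+\ \ [+-]$ |
| $W$ | $-\ \ [--]$ | $-\ \ [+-]$ | $-\ \ [-+]$ | $+\ \ [++]$ |
| named points | $c$ | $a,e,w$ | $u,v$ | $b,f$ |

The edges $vw$ and $fw$ are primitive. So $Z$ and $S$ share only the lattice points $v^\pm,w^\pm$, while $S$ and $W$ share only $f,w^\pm$, and $Z$ and $W$ share only $w^\pm$. The signs agree at all these points. They also agree with the coefficients of $g$ at $e,u,b,v\in Z$ and at $a,c,v\in S$.

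The polynomial of the cell $G^\pm$ is the square of a monomial times $g(X,Y)$, where
$$X=x^{\pm1},\qquad Y=x^{2l}y^{\pm1} \tag{2}$$
for some integer $l$ and independent signs. This substitution preserves each quadrant. So Lemma 1 describes the chart of every $G^\pm$ with unchanged labels.

On the exceptional triangle of Lemma 3, a monomial change and a rescaling turn the polynomial into $(\xi-1)(\xi-\lambda)\pm\zeta$. This parabola is nondegenerate and has two distinct positive roots. Its chart is that of the two unimodular triangles obtained by cutting at $b$, with signs $+,-,+$ at $u,b,v$. We use this cut when describing the chart.

Viro's theorem now gives a nondegenerate polynomial $F_t$ with Newton polygon $\Delta$.

## 5. Counting ovals

Let $V_0=\mathbb P(1,1,4)$ be the toric surface of $\Delta$.

**Proposition 4.** *The real curve defined by $F_t$ in $V_0$ has exactly $M-4\sum_jN_j$ components. The number of marked ovals is at least*
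$$\tfrac32k(k-1)-\sum_j(3N_j+1).$$

*Proof.* Fix a zone $U$. In each quadrant, exactly one parity class has the sign opposite to the other three. The table gives, in brackets, the quadrant in which each class is singled out in this way.

The vertices of a unimodular triangle lie in three different classes. So in a given quadrant the curve crosses a triangle exactly when it has a vertex of the singled-out class, and then it cuts off that vertex.

The chart over $U$ is therefore a union of curves $U(\mathbf m)$, indexed by the lattice points $\mathbf m\in U$. The curve $U(\mathbf m)$ lies in the bracketed quadrant and goes around $\mathbf m$ through the triangles of $U$.

If $\mathbf m$ is interior to $U$, then $U(\mathbf m)$ is an oval. From the table, in $Z$ and $W$ it is marked when $\mathbf m$ is not even. In $S$ it is marked when $\mathbf m$ is even.

A primitive segment $\mathbf m\mathbf m'$ of $\partial\Delta$ corresponds to one real point of the curve on the toric boundary. The arcs around $\mathbf m$ and $\mathbf m'$ join at that point.

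Call the *special points* of tile $j$ the point $f$ and all lattice points of $G^+\cup G^-$ except $e$. There are $7N+9$ of them, all interior to $\Delta$. The even ones are the images of $(0,2),(2,2),\dots,(2N,2)$, which are $2N+2$ points. So $5N+7$ special points are not even.

Every non-special interior lattice point of $\Delta$ is interior to a zone, and so gives one oval. The other curves of tile $j$ close up as follows, by Lemma 1 and the bracketed quadrants.

| component | quadrant | number | counted as marked |
|---|---|---|---|
| ovals in $G^\pm$ | $++$ or $+-$ | $2N$ | yes |
| $A_4^\pm\cup Z(u^\pm)$ | $++$ | $2$ | yes |
| $A_5^\pm\cup S(c^\pm)$ | $-+$ | $2$ | yes |
| $A_6^\pm\cup Z(b^\pm)$ | $-+$ | $2$ | yes |
| $A_1^+\cup S(a)\cup A_1^-$ | $++$ | $1$ | no |
| $A_{2,i}^+\cup A_{2,i}^-$ | $(+,(-1)^i)$ | $N-1$ | no |
| $A_3^+,\ Z(v^+),\ S(w^+),\ W(f),\ S(w^-),\ Z(v^-),\ A_3^-$, in cyclic order | $++$ | $1$ | no |
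| $S(f)$ and all $W(\mathbf m)$ with $\mathbf m\in[w^-,w^+]$ | joined in $+-$ | $1$ | no |

This gives $3N+8$ components, of which at least $2N+6$ are marked.

What remains are the paths $A_7^\pm\cup S(v^\pm)$ and the arcs of $Z$ around points of $\partial\Delta$. The path $A_7^\pm\cup S(v^\pm)$ lies in the quadrant $--$. It joins the arc of $Z(e)$ ending on $eu^\pm$ to the arc $Z(w^\pm)$. Hence, for each of the $T+1$ pieces of $Z$, these arcs and paths form one circle running once around that piece.

All arcs are now used. The total number of components is
$$(M-1)-\sum_j(7N_j+9)+\sum_j(3N_j+8)+(T+1)=M-4\sum_jN_j .$$

The lattice points interior to $S$ are the images of $(0,3)$ and $(0,4)$. Two of them are not even, and the other two give marked ovals. So the non-special interior points give at least as many marked ovals as there are non-even points among them. The number of marked ovals is therefore at least
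$$\tfrac32k(k-1)-\sum_j(5N_j+7)+\sum_j(2N_j+6).\qquad∎$$

We now fix $t$. If $\nu(i,j)=\alpha i+\beta j+\tau$ on a cell $\Gamma$, then
$$t^{-\tau}F_t(t^{-\alpha}x,t^{-\beta}y)\longrightarrow F_\Gamma\qquad(t\to0).$$
For each pentagon $G^\pm$, transport its set $K$ to the $(x,y)$-torus by (2) and this rescaling.

Different cells have different gradients $(\alpha,\beta)$, so the $2T$ transported sets are disjoint for small $t$. By Lemma 2, on each of them $F_t$ has property $(*)$ in the corresponding coordinates $(X,z)$. Fix such a $t$ and write $F=F_t=\sum F_{ij}x^iy^j$.

## 6. Passing to the plane

Define a polynomial of weighted degree $2k$ on $\mathbb P(1,1,1,2)$ by
$$\Psi(x_0,x_1,x_2,y)=\sum F_{ij}\,x_0^{\,2k-2j-\lceil i/2\rceil}\,x_1^{\,i\bmod2}\,x_2^{\lfloor i/2\rfloor}\,y^j .$$
The exponents are nonnegative because $i+4j\le4k$. For real $s$, consider the surface
$$V_s=\{x_0x_2-x_1^2=sy\}.$$

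For $s=0$ this is the toric surface of $\Delta$, and $\Psi(1,x,x^2,y)=F(x,y)$. For $s\ne0$, eliminating $y$ identifies $V_s$ with $\mathbb P^2$. The equation $\Psi=0$ then defines a real plane curve $\Sigma_s$ of degree $2k$.

**Lemma 5.** *For small $s\ne0$, the curve $\Sigma_s$ is nonsingular and has $M-4\sum N_j$ ovals. The marked ovals become even ovals if $s<0$. They become odd ovals if $s>0$ and $k$ is odd. Property $(*)$ holds on each of the $2T$ sets $K$.*

*Proof.* By the table, $F_{0k}<0$. So $\{\Psi=0\}$ misses the singular point $O=(0:0:0:1)$. Away from $O$ the surfaces $V_s$ form a smooth family. The curve in $V_0$ is nonsingular because $F$ is nondegenerate. Hence the nearby curves are nonsingular.

The real locus of $\mathbb P(1,1,1,2)\setminus\{O\}$ is $\mathbb{RP}^2\times\mathbb R$, with second coordinate $\eta=y/(x_0^2+x_1^2+x_2^2)$. The sign of $\Psi$ is well defined there. Choose $L$ so large that this sign equals the sign of $-\eta^k$ for $|\eta|\ge L$.

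For small $|s|$, including $s=0$, the sets $V_s(\mathbb R)\cap\{|\eta|\le L\}$ are annuli. By Ehresmann's theorem they form a trivial family, together with the curves in them. So the number of ovals and the positive disks are preserved.

For $s\ne0$, this annulus is a thin neighbourhood of the conic $x_0x_2=x_1^2$ in $\mathbb{RP}^2$. The complementary Möbius band lies where $x_0x_2<x_1^2$, that is, where $s\eta<0$.

On this band $\Psi<0$ if $s<0$, and $\Psi>0$ if $s>0$ and $k$ is odd. The band is outside every oval, and $\Psi$ changes sign across each oval. This gives the stated parities.

Finally, in the chart $x_0=1$ use the coordinates $x=x_1$ and $y=(x_2-x_1^2)/s$. The equation of $\Sigma_s$ is $\Psi(1,x,x^2+sy,y)=0$. Its left side tends to $F$ uniformly on compact sets as $s\to0$, so $(*)$ persists. ∎

## 7. Moving the branch points

Fix $s$ as in Lemma 5. We modify $\Sigma_s$ inside each set $K$, where its equation is $(z-h)^2=D$.

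Choose $\xi_1<\dots<\xi_{4N+2}$ in $(-\rho',-\rho)$, and put $\Pi(X)=\prod(X-\xi_i)$.

**Lemma 6.** *There is a smooth function $\widetilde D\colon\mathbb A\to\mathbb C$ such that:*

1. *$\widetilde D(\bar X)=\overline{\widetilde D(X)}$ and $|\widetilde D|<\frac1{16}$;*
2. *$\widetilde D=D$ near $\partial\mathbb A$;*
3. *$\widetilde D$ vanishes only at the $\xi_i$, and near them it is holomorphic with simple zeros;*
4. *on the real axis, $\widetilde D$ has the sign of $\Pi$.*

*Proof.* The functions $D$ and $\Pi$ have the same number of zeros in $\mathbb A$. By the argument principle, $D/\Pi$ has the same winding number $\kappa$ on both boundary circles.

By symmetry, its argument increases by $\pi\kappa$ along an upper semicircle. It is positive at both ends of that semicircle, so $\kappa$ is even.

Take thin collars of the two circles, containing no zero of $D$ or $\Pi$. On them $D/(\Pi X^\kappa)$ has winding number zero and is positive at $\rho$ and $\rho'$. So it equals $\exp\Lambda$ for a holomorphic $\Lambda$ with $\Lambda(\bar X)=\overline{\Lambda(X)}$.

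Let $\chi$ be a real smooth function of $|X|$, supported in the collars and equal to 1 near $\partial\mathbb A$. Put
$$\widetilde D=\psi\,\Pi\,X^\kappa\exp(\chi\Lambda).$$
Here $\psi$ is a smooth function of $|X|$ with values in $(0,1]$. It equals 1 near $\partial\mathbb A$. It drops to a small constant within the region where $\chi=1$, and keeps that value on the rest of $\mathbb A$. If the constant is small enough, all four properties hold. ∎

*Proof of the Theorem.* In each set $K$, replace $\Sigma_s$ by
$$(z-h(X))^2=\widetilde D(X).$$
This surface stays in $|z-1|<\frac38$ and agrees with $\Sigma_s$ near $\partial K$. Near the points over the $\xi_i$ it is a nonsingular holomorphic curve. Elsewhere in $K$ it is locally a smooth graph over $X$, which orients it. We obtain a smooth, closed, oriented, conjugation-invariant surface $\Sigma\subset\mathbb{CP}^2$.

*Degree.* By (2), $X$ is a constant multiple of $x^{\pm1}$. A line $x_1=\mathrm{const}\cdot x_0$ with a large constant therefore misses every $K$. It meets $\Sigma$ exactly as it meets $\Sigma_s$. So $\Sigma$ has degree $2k$.

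*Symplecticity.* The surface $\Sigma$ is holomorphic outside a compact subset of the chart $x_0=1$ that avoids the new branch points. This subset is covered by finitely many graphs $x_2=\phi(x_1)$ over bounded disks, with $\phi$ and $d\phi$ bounded.

Apply the real projective transformation $x_2\mapsto\varepsilon x_2$. As $\varepsilon\to0$, these graphs converge in $C^1$ to pieces of the complex line $x_2=0$. So the Fubini–Study form is positive on them for small $\varepsilon>0$. The holomorphic part stays holomorphic. The image of $\Sigma$ is thus a nonsingular real pseudoholomorphic curve.

*Ovals.* The real part of $K$ consists of two rectangles. In the one over $[\rho,\rho']$, the curve consists of two disjoint graphs both before and after the replacement.

In the one over $[-\rho',-\rho]$, the old curve consists of two arcs. One has both ends on the left side, the other has both ends on the right side, and $\Psi<0$ between them. The new curve consists of two arcs with the same ends, together with $2N$ empty ovals between them. These ovals lie over the intervals $[\xi_{2i},\xi_{2i+1}]$, $1\le i\le 2N$.

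Up to isotopy, each replacement therefore adds $2N$ empty ovals in a region where $\Psi<0$ and changes nothing else. The new ovals have the same parity as the marked ones.

Tile $j$ has two sets $K$, so it gains $4N_j$ ovals. By Proposition 4 and Lemma 5, $\Sigma$ has exactly $M$ ovals. The marked and new ovals together number at least
$$\tfrac32k(k-1)+\sum_j(N_j-1)=\tfrac32k(k-1)+E(k).$$
They are all even if $s<0$. They are all odd if $s>0$ and $k$ is odd. ∎

## 8. Remarks

**Degree 32.** For $k=16$ there is one tile, with $N=4$, in the triangle with vertices $(0,0),(64,0),(0,16)$. Its points are $e=(0,5)$, $a=(4,5)$, $f=(5,5)$ and
$$c^+=(10,6),\quad u^+=(1,6),\quad v^+=(21,8),\quad w^+=(28,9),$$
$$c^-=(18,4),\quad u^-=(9,4),\quad v^-=(45,2),\quad w^-=(60,1).$$
The algebraic curve $\Sigma_s$ has 450 ovals. Section 7 adds 16, which gives $M=466$.

**The last step has no direct algebraic version.** One would like to replace $\lambda q$ in $g_0$ by a polynomial $\tilde q$ of degree $N$ for which all $2N+1$ nodes lie over distinct negative values of $X$. The nodes lie over the roots of $1+Xq(q-\tilde q)$. This polynomial takes the value 1 at $0,1,\dots,N$. By Rolle's theorem its derivative, of degree at most $2N$, would have $N$ positive roots and $2N$ negative roots. This is impossible, so an algebraic counterexample would need a further idea.

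## References

- [BBR] B. Bertrand, E. Brugallé, A. Renaudineau, *Haas' theorem revisited*, Épijournal Géom. Algébrique 1 (2017); arXiv:1609.01979.
- [Br] E. Brugallé, *Real plane algebraic curves with asymptotically maximal number of even ovals*, Duke Math. J. 131 (2006); arXiv:math/0411097.
- [C+] D. Coles, N. Dutta, S. Jiang, R. Morrison, A. Scharf, *Tropically planar graphs*, arXiv:1908.04320.
- [Ga] A. Gabard, *A little scholium on Hilbert–Rohn via the total reality of M-curves: Riemann's flirt with Miss Ragsdale*, arXiv:1304.5986.
- [G1] Z. Geiselmann et al., *Limits of combinatorial patchworking*, arXiv:2602.06888.
- [G2] Z. Geiselmann, M. Joswig, L. Kastner, M. Wack, *Complete enumeration of maximal T-curves in degrees eight and nine*, arXiv:2611.16659.
- [Ha] B. Haas, *Real algebraic curves and combinatorial constructions*, thesis, Universität Basel, 1997.
- [I1] I. Itenberg, *Contre-exemples à la conjecture de Ragsdale*, C. R. Acad. Sci. Paris 317 (1993).
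- [I2] I. Itenberg, *Counter-examples to Ragsdale conjecture and T-curves*, Contemp. Math. 182 (1995).
- [IMS] I. Itenberg, G. Mikhalkin, E. Shustin, *Tropical Algebraic Geometry*, Birkhäuser, 2007.
- [NP] *Non-primitive combinatorial patchworking of maximal real algebraic plane curves*, arXiv:2612.02308.
- [O1] S. Orevkov, *Link theory and oval arrangements of real algebraic curves*, Topology 38 (1999).
- [O2] S. Orevkov, *Algebraically unrealizable complex orientations of plane real pseudoholomorphic curves*, Geom. Funct. Anal. 31 (2021); arXiv:2010.09130.
- [Ra] V. Ragsdale, *On the arrangement of the real branches of plane algebraic curves*, Amer. J. Math. 28 (1906).
- [V1] O. Viro, *Curves of degree 7, curves of degree 8, and the Ragsdale conjecture*, Soviet Math. Dokl. 22 (1980).
- [V2] O. Viro, *Progress in the topology of real algebraic varieties over the last six years*, Russian Math. Surveys 41 (1986).
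- [V3] O. Viro, *Patchworking real algebraic varieties*, arXiv:math/0611382.
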